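\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dive}{div}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}

\title{Partial regularity for the profile of epitaxially strained films in dimension three and higher.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} Consider a linearly elastic film in $\R^N$, $N\geq 3$, that lies on a rigid substrate, is bounded from above by the graph of a function $h$, and minimizes the sum of its elastic energy and its area. Minimizers are known to exist with $h$ in $BV$ and with vertical cracks. We show that almost every point where $h$ is not constrained has a neighborhood in which $h$ is real analytic and above which the film has no crack. More precisely, outside a set of Hausdorff dimension at most $N-2$, this holds at every such point where the film has finite slope. The main tool is a Korn--Poincar\'e inequality under a graph, whose exceptional set can be removed without leaving the class of graphs.

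\section*{Introduction}

Let $n\geq 2$ and $N=n+1$. Points of $\R^N$ are written $(x,z)$ with $x\in\R^n$. Let $\omega\subset\R^n$ be a bounded Lipschitz domain such that $tx\in\omega$ for all $x\in\partial\omega$ and $0<t<1$. A film is described by a profile $h:\omega\to[0,M]$ and by a displacement $u$ defined on
$$\Omega_h:=\{(x,z);\ x\in\omega,\ z<h(x)\}.$$
In the substrate $\{z<0\}$ we impose $u=u_0$, where the affine map $u_0$ represents the mismatch between two crystal lattices. Let $e(u)$ be the symmetric part of $\nabla u$, let $Q(e)=\C e:e$ be a positive definite quadratic form on symmetric matrices, and set $F(\xi):=\sqrt{1+|\xi|^2}$. The energy of a smooth film is
$$G(u,h):=\int_{\Omega_h\cap\{z>0\}}Q(e(u))+\int_\omega F(\nabla h).$$

Along a minimizing sequence, narrow valleys can close up into vertical cracks. Crismale and Friedrich \cite[Section 2.2]{CF} computed the lower semicontinuous envelope of $G$, starting from $C^1$ profiles, for the convergence of $u\1_{\Omega_h}$ in measure and of $h$ in $L^1$. It is finite only if $h\in BV(\omega)$ and $u=u\1_{\Omega_h}\in GSBD^2(\omega\times(-1,M+1))$, and then it is given by
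\begin{equation}\label{relax}
\overline G(u,h)=\int_{\Omega_h\cap\{z>0\}}Q(e(u))+S(\omega),
\end{equation}
where $S$ is the measure on $\omega$ defined by
$$S(B):=\HH^n\big(\partial^*\Omega_h\cap(B\times\R)\big)+2\HH^n\big(J_u'\cap\Omega_h^1\cap(B\times\R)\big).$$
Here $\Omega_h^1$ is the set of points of density one of $\Omega_h$, and $J_u'$ is the union of the upward vertical half-lines issued from the jump set $J_u$. We call $J'_u\cap\Omega_h^1$ the set of cracks. They also proved that for $0<m<M|\omega|$, the minimum of $\overline G$ under the constraint $\int_\omega h=m$ is attained. The word \emph{minimizer} will always refer to this problem.

For $N=2$ the model goes back to Bonnetier and Chambolle \cite{BC}, and its minimizers are well understood. Fonseca, Fusco, Leoni and Morini \cite{FFLM}, and Fusco and Morini \cite{FM} for a rigid substrate, proved that there are finitely many cusps and cracks, and that the free part of the profile is analytic on an open dense set. These proofs start from an interior ball condition, obtained by a planar argument of Chambolle and Larsen \cite{CL}. For $N\geq3$ one has existence and relaxation \cite{CS,CF}, and criteria for the stability of profiles that are assumed to be smooth \cite{Bo}. To our knowledge the regularity of the minimizing profile has remained open, and it was not even known to be continuous on some open set.

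\begin{defin}
Let $(u,h)$ be a minimizer. A point of $\omega$ is \emph{regular} if it lies in a ball $B$ in which $h$ agrees almost everywhere with a real analytic function with values in $(0,M)$, the cracks have zero measure in $B\times\R$, and $u$ is analytic in $\{x\in B,\ 0\leq z\leq h(x)\}$.
\end{defin}

Regular points form an open set, and our first result says that this set is large.

\begin{theo}\label{th1}
For every minimizer, almost every point of $\{0<h<M\}$ is regular.
\end{theo}

Above a crack or a vertical wall, the area over a ball of radius $r$ is much larger than $r^n$. Up to a set of dimension $N-2$, such an excess of area turns out to be the only obstruction.

\begin{defin}
We say that $x_0\in\omega$ is a point of \emph{finite slope} if $\limsup_{r\to0}r^{-n}S(B(x_0,r))<+\infty$. By the Poincar\'e inequality, the mean value of $h$ on $B(x_0,r)$ is then equal to $h(x_0)+O(r)$ for some number $h(x_0)$. We say that $x_0$ is \emph{free} if $0<h(x_0)<M$.
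\end{defin}

\begin{theo}\label{th2}
For every minimizer, the set of free points of finite slope that are not regular is $\sigma$-finite for $\HH^{N-2}$.
\end{theo}

Since $S$ is a finite measure, almost every point has finite slope, so Theorem \ref{th2} implies Theorem \ref{th1}. For any Radon measure on $\omega$, the set where its upper $(n-1)$-dimensional density is positive is $\sigma$-finite for $\HH^{n-1}$ (see \cite[Theorem 2.56]{AFP}). Both theorems therefore follow from our main result.

\begin{theo}\label{main}
For every minimizer there is a positive Radon measure $\mu$ on $\omega$ with the following property. If $x_0$ is a free point of finite slope and $\mu(B(x_0,r))=o(r^{n-1})$ as $r\to0$, then $x_0$ is regular.
\end{theo}

Up to a constant multiple of Lebesgue measure, $\mu$ is the mean curvature of the profile. We prove nothing here about vertical walls, about the cracks themselves, or about the contact with $\{z=0\}$ and $\{z=M\}$.

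Let us explain the difficulty on an example. Take a flat film and drill in it a very thin vertical shaft of depth $1$. No competitor that changes the film only in a small ball around the mouth can close the shaft, because this would leave a cavity. One has to fill it along its whole depth. Thus we must work in cylinders $B(x,r)\times\R$, which contain about $1/r$ cubes of size $r$, and we cannot afford an error proportional to the elastic energy of each cube. For this reason we measure the distance from $u$ to a solution of the elasticity system with bounded strain, and we renew this solution at each scale.

There is a second difficulty. The Korn inequality of Cagnetti, Chambolle and Scardia \cite{CCS} controls a displacement outside an exceptional set of small perimeter. For the Griffith energy one can isolate such sets with new cracks, as in \cite{CCI}. Here we are only allowed to dig from above. Lemma \ref{dig} shows that this is enough. Its proof uses a stopping time. The technique of walling off the stopping balls along a cutting sphere, so that thin tubes of material cannot carry energy across it, comes from the Mumford--Shah problem \cite{Da,Le}.

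Section \ref{s1} treats the area functional alone, by De Giorgi's harmonic approximation in the form used for linear growth in \cite{AG}. In Section \ref{s2} we replace the minimizer by a sequence of Lipschitz films and we show that they are flat near $x_0$. As in the planar theory, we use there that removing material never increases the elastic energy. Section \ref{s3} contains the two constructions needed to build competitors. In Section \ref{s4} we prove the decay of energy and Theorem \ref{main}.

\section{Decay of excess for the area functional}\label{s1}

We write $B_r$ for the ball $B(0,r)$ of $\R^n$. A number $L\geq1$ will bound the slopes, and $C$ denotes constants that depend only on $n$, $Q$ and $L$. Set $V(\xi):=F(\xi)-1$, for scalars as well as for vectors. This function is convex, $1$-Lipschitz, and comparable to $\min(|\xi|,|\xi|^2)$. For $|p|\leq L+1$ we have
\begin{equation}\label{taylor}
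C^{-1}V(\xi)\leq F(p+\xi)-F(p)-DF(p)\cdot\xi\leq CV(\xi).
\end{equation}
In this section $|p|\leq L$ and $g$ is a Lipschitz function on $B_1$. For $\delta>0$ we set
$$d(g,\delta):=\sup_{g'}\int_{B_1}F(p+\nabla g)-F(p+\nabla g'),$$
where the supremum is over the Lipschitz functions $g'$ such that $g'=g$ outside $B_{1/2}$ and $\int_{B_1}|g'|\leq\delta$.

\begin{lem}\label{cacc}
Let $\gamma\in C^2(\overline B_{3/8})$ satisfy $|\nabla\gamma|\leq1$ and $\int_{B_1}|g|+\int_{B_{3/8}}|\gamma|\leq\delta$. Then for $q:=g-\gamma$ and $0<\tau<\frac18$,
$$\int_{B_{1/4}}V(\nabla q)\leq C\int_{B_{3/8}}\Big(\tau V(\nabla q)+\tau^{-2}V(q)+\|D^2\gamma\|_\infty|q|\Big)+Cd(g,\delta).$$
\end{lem}

{\bf Proof :} There is an annulus of width $\tau$ in $B_{3/8}\setminus B_{1/4}$ that carries at most $16\tau$ times the integral of $V(\nabla q)$. Let $\eta$ be a cutoff function that goes from $1$ to $0$ across this annulus, and take $g'=g-\eta q$. Expand $F(p+\nabla g)$ and $F(p+\nabla g')$ around $p+\nabla\gamma$. The difference of the linear terms is $\int DF(p+\nabla\gamma)\cdot\nabla(\eta q)$, which is bounded by $C\|D^2\gamma\|_\infty\int|q|$. The two remainders cancel outside the annulus. The one for $g'$ vanishes where $\eta=1$, and is at most $CV(\nabla q)+C\tau^{-2}V(q)$ in the annulus. We conclude with \eqref{taylor}.\qed

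\begin{lem}\label{area}
For every $\theta\in(0,\frac14]$ there is $\varepsilon_1=\varepsilon_1(n,L,\theta)>0$ with the following property. If $0<E\leq\varepsilon_1$,
$$\int_{B_1}V(\nabla g)+V(g)\leq E\quad\text{and}\quad d(g,E^{1/4})\leq\varepsilon_1E,$$
then there is an affine function $l$ such that $|l(0)|+|\nabla l|\leq C\sqrt E$ and
$$\theta^{-n}\int_{B_\theta}V(\nabla g-\nabla l)+V\Big(\frac{g-l}{\theta}\Big)\leq C\theta^2E.$$
\end{lem}

{\bf Proof :} Take a sequence of data that satisfy the hypotheses with $\varepsilon_1\to0$. It is enough to obtain the conclusion along a subsequence. We omit the index and set $\lambda=\sqrt E$. By Jensen's inequality $\int|g|+|\nabla g|\leq C\lambda$, so we may assume that $g/\lambda\to f$ in $L^1(B_1)$ and $p\to p_\infty$.

Take $g'=g+t\lambda\varphi$ with $\varphi\in C_c^\infty(B_{1/2})$. Since $D^2F$ is bounded and $|DF(p+\xi)-DF(p)-D^2F(p)\xi|\leq CV(\xi)$, we get after dividing by $\lambda^2$
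$$0\leq t\int D^2F(p)\nabla(g/\lambda)\cdot\nabla\varphi+t^2\int|\nabla\varphi|^2+o(1).$$
We pass to the limit and let $t\to0^\pm$. Then $\dive(D^2F(p_\infty)\nabla f)=0$ in $B_{1/2}$, hence $\|f\|_{C^2(B_{7/16})}\leq C$.

Set $\gamma=\lambda f$. If $g_s$ is the mollification of $g$ at a small scale $s$, convexity gives $\int_{B_{3/8}}V(g-g_s)\leq s\lambda^2$. Moreover $|g_s-\gamma|\leq (Cs+o(1))\lambda$ on $B_{3/8}$. As $s$ is arbitrary, $\int_{B_{3/8}}V(g-\gamma)=o(\lambda^2)$. We also have $\|D^2\gamma\|_\infty\int_{B_{3/8}}|g-\gamma|=o(\lambda^2)$. Lemma \ref{cacc}, in which $\tau$ is arbitrary, now yields $\int_{B_{1/4}}V(\nabla g-\nabla\gamma)=o(\lambda^2)$. The conclusion follows if $l$ is the first order Taylor polynomial of $\gamma$ at $0$.\qed

\section{Some geometric lemmas}\label{s2}

\subsection{Approximation by Lipschitz films}

A pair $(u,h)$ is \emph{admissible} if $h:\omega\to[0,M]$ is locally Lipschitz, $u\in H^1(\Omega_h\cap\{z>-1\})$, $u=u_0$ for $z<0$, and $G(u,h)<+\infty$. Such a pair has no cracks, so $\overline G(u,h)=G(u,h)$ by \eqref{relax}. We say that it is \emph{$(\Lambda,\kappa)$-minimal} if
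\begin{equation}\label{almost}
G(u,h)\leq G(\hat u,\hat h)+\Lambda\int_\omega|\hat h-h|+\kappa\quad\text{for all admissible }(\hat u,\hat h).
\end{equation}
None of our constants will depend on the Lipschitz norm of $h$.

\begin{lem}\label{approx}
Let $(u,h)$ be a minimizer. There are $\Lambda\geq0$, positive numbers $\kappa_j\to0$, and $(\Lambda,\kappa_j)$-minimal pairs $(u_j,h_j)$ of bounded energy, such that $h_j\to h$ in $L^1$ and $F(\nabla h_j)dx\rightharpoonup S$ as measures on $\omega$.
\end{lem}

{\bf Proof :} We first show that $\overline G(u,h)\leq G(\hat u,\hat h)+\Lambda|\hat m-m|$ for every admissible pair, where $\hat m=\int\hat h$. If $\hat m\geq m$, replacing $\hat h$ by $(m/\hat m)\hat h$ does not increase $G$. If $\hat m<m$, consider the profile $\min(\hat h+t,M)$ with the displacement $\hat u(x,z-t)+t\partial_zu_0$. The energy increases by at most $t|\omega|Q(e(u_0))$. As long as the volume is less than $m$, its derivative in $t$ is at least $|\omega|-m/M>0$. This proves the claim.

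Now take admissible pairs $(u_j,h_j)\to(u,h)$, with $h_j$ of class $C^1$, such that $G(u_j,h_j)\to\overline G(u,h)$. By the claim they satisfy \eqref{almost} with $\kappa_j\to0$.

Formula \eqref{relax} also holds with $tQ$ in place of $Q$, and with any ball $B\subset\omega$ in place of $\omega$. Letting $t\to0$ gives $S(B)\leq\liminf\int_BF(\nabla h_j)$. Letting $t\to+\infty$ on $\omega$ shows that the elastic term is lower semicontinuous along our sequence, so that $\limsup\int_\omega F(\nabla h_j)\leq S(\omega)$. Every weak limit of $F(\nabla h_j)dx$ is thus at least $S$ and has mass at most $S(\omega)$. It is therefore equal to $S$.\qed

\subsection{Flatness and general assumptions}

Let $(u,h)$ be admissible, let $B=B(x,r)$ be compactly contained in $\omega$, and let $\ell$ be an affine function. With $g=h-\ell$, the \emph{area excess} is
$$\A:=r^{-n}\int_BV(\nabla g)+V(g/r).$$
We say that $h$ is \emph{$\delta$-flat} in $B$ with respect to $\ell$ if
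$$r^{-n-1}\int_B|g|\leq\delta^2\quad\text{and}\quad r^{-n}\int_{B\cap\{|g|<r\}}|\nabla g|\leq\delta^2.$$
This holds when $\A$ is small enough. The converse is false, because of deep and thin shafts.

A \emph{reference field} for $(B,\ell)$ is a map $w:B\times\R\to\R^N$, of class $H^1$ on bounded sets, such that $w=u_0$ for $z<0$, $e(w)$ is bounded, and $\dive\C e(w)=0$ in $\{0<z<\ell-r\}$. For instance $u_0$ is one. The corresponding \emph{elastic excess} is
$$\W:=r\|e(w)\|^2_{L^\infty(B\times(0,\infty))}+r^{-n}\int_{\Omega_h\cap(B\times\R)}|e(u-w)|^2.$$

\begin{defin}[Hypothesis $H(L,\delta)$]
We say that $H(L,\delta)$ holds in $B$ if\\
i) $(u,h)$ is $(\Lambda,\kappa)$-minimal,\\
ii) $|\nabla\ell|\leq L$ and $\ell\geq10r$ on $B$,\\
iii) $\A\leq L$ and $h$ is $\delta$-flat in $B$ with respect to $\ell$,\\
iv) $w$ is a reference field for $(B,\ell)$.
\end{defin}

No bound on $\W$ is required. We can always reduce to $B=B_1$ by translating, dividing lengths by $r$ and dividing displacements by $\sqrt r$. This preserves $\A$ and $\W$, and replaces $(\Lambda,\kappa)$ by $(\Lambda r,\kappa r^{-n})$. It also changes $\omega$, $M$ and $u_0$, on which our constants do not depend.

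\subsection{The blow-up lemma}

We fix a minimizer and the sequence of Lemma \ref{approx}. After extraction, $Z_j:=DF(\nabla h_j)$ converges weakly-$*$ in $L^\infty$ to a field $Z$. We define
$$\mu:=\dive Z+2\Lambda\,dx.$$
Let $\varphi\in C^1_c(\omega)$ be nonnegative, and let $\Psi(x,z)$ be a $C^1$ function with bounded gradient such that $|\Psi|\leq\varphi$. Set $\varphi_j:=\varphi\pm\Psi(x,h_j)\geq0$. We use in \eqref{almost} the profile $(h_j-t\varphi_j)_+$ and the restriction of $u_j$. Since $F(\xi+\xi')\leq F(\xi)+DF(\xi)\cdot\xi'+|\xi'|^2/F(\xi)$, we find
$$\int Z_j\cdot\nabla\varphi_j\leq2\Lambda\int\varphi+t\big(\|\nabla\varphi\|_\infty+\|\nabla\Psi\|_\infty\big)^2\int F(\nabla h_j)+\frac{\kappa_j}{t}.$$
With $t=\sqrt{\kappa_j}$ this gives, as $j\to\infty$,
\begin{equation}\label{curv}
\Big|\int Z_j\cdot\nabla\big(\Psi(x,h_j(x))\big)\,dx\Big|\leq\langle\mu,\varphi\rangle+o(1),
\end{equation}
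uniformly in $\Psi$ when $\varphi$ and a bound for $\nabla\Psi$ are fixed. The case $\Psi=0$ shows that $\mu$ is a positive Radon measure. This is the measure of Theorem \ref{main}.

\begin{lem}[Blow-up]\label{blow}
Let $x_0$ be a point of finite slope such that $\mu(B(x_0,r))=o(r^{n-1})$. There is $L$ such that, for every $\delta>0$ and every sufficiently small $r$, we can find an affine function $\ell_r$ with $|\nabla\ell_r|\leq L$ and with the following property. For all large $j$, the profile $h_j$ is $\delta$-flat in $B(x_0,r)$ with respect to $\ell_r$, and its area excess is at most $L$.
\end{lem}

{\bf Proof :} Let $C_0$ be such that $S(\overline B(x_0,r))\leq C_0r^n$ for small $r$. Suppose that the conclusion fails along a sequence $r_k\to0$, for an $L$ which is large compared to $C_0$. After extraction, $(h(x_0+r_k\,\cdot)-h(x_0))/r_k$ converges in $L^1_{loc}(\R^n)$ to a function $f$ with
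$$|Df|(B_R)\leq C_0R^n\quad\text{and}\quad\int_{B_R}|f|\leq C(n)C_0R^{n+1}\quad\text{for all }R.$$
Set $f_k:=(h_{j_k}(x_0+r_k\,\cdot)-h(x_0))/r_k$. For every sequence $j_k$ that grows fast enough, $f_k\to f$ in $L^1_{loc}$ and $\limsup\int_{B_R}F(\nabla f_k)\leq C_0R^n$ for every integer $R$. Moreover, by \eqref{curv} and because $r_k^{1-n}\mu(B(x_0,Rr_k))\to0$,
\begin{equation}\label{stat}
\int DF(\nabla f_k)\cdot\nabla\big(\Psi(x,f_k)\big)\,dx\to0
\end{equation}
for every $\Psi$ which has finite $C^1$ norm and vanishes for $|x|$ large.

Let us show that $f$ minimizes the area. Let $(Y,Y_0)$ be a weak-$*$ cluster point of the unit vectors $(\nabla f_k,1)/F(\nabla f_k)$. Then $|(Y,Y_0)|\leq1$, and $\dive Y=0$ by \eqref{stat}. Take $\Psi=\eta(x)\beta(z)$, where $\eta\in C_c^1$ is nonnegative, $\beta$ is bounded and $0\leq\beta'\leq1$. Since $DF(\xi)\cdot\xi=F(\xi)-1/F(\xi)$, we get along a subsequence
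$$\int\eta\beta'(f_k)F(\nabla f_k)\to-\int\beta(f)Y\cdot\nabla\eta+\int\eta\beta'(f)Y_0.$$
By convexity, $F(\nabla\beta(f_k))\leq\beta'(f_k)F(\nabla f_k)+1-\beta'(f_k)$. We use the lower semicontinuity of the area twice, first as $k\to\infty$ and then as $\beta$ tends to the identity, and we obtain
$$\int\eta\sqrt{1+|Df|^2}\leq-\int fY\cdot\nabla\eta+\int\eta Y_0.$$
Let $\tilde f\in BV_{loc}$ agree with $f$ outside a compact set, and take $\eta=1$ near this set. The right-hand side is unchanged if $f$ is replaced by $\tilde f$. It is then at most $\int\eta\sqrt{1+|D\tilde f|^2}$, as we see by mollifying $\tilde f$ and using $\dive Y=0$. So $f$ is a local minimizer of the area in $\R^n$.

We now use three classical facts \cite[Chapters 14 and 17]{Gi}. Such a minimizer is a smooth solution of the minimal surface equation. It satisfies $\sup_{B_R}|f|\leq C(n)(R+R^{-n}\int_{B_{3R}}|f|)$. An entire solution with at most linear growth is affine. Hence $f$ is affine, and its gradient $p$ satisfies $|p|\leq C_0/|B_1|$.

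Set $g_k=f_k-f$, and use \eqref{stat} with $\Psi=\eta(x)\arctan(z-f(x))$. Since $g_k\to0$ in $L^1_{loc}$,
$$\int\frac{\eta}{1+g_k^2}\big(DF(p+\nabla g_k)-DF(p)\big)\cdot\nabla g_k\to0.$$
By convexity and \eqref{taylor}, $\int_{B_1\cap\{|g_k|<1\}}V(\nabla g_k)\to0$. Thus for large $k$ the function $f_k$ is $\delta$-flat in $B_1$ with respect to $f$, with area excess at most $2C_0+1$.

But $f$ does not depend on the $j_k$. By our assumption we could have chosen each $j_k$, as large as we like, so that this last property fails. This is a contradiction.\qed

\section{Extension and excavation under a graph}\label{s3}

We will use the following result of \cite{CCS}.

\medskip\noindent
{\bf (K)} \emph{Let $U\subset\R^N$ be a bounded Lipschitz domain. For every $f\in GSBD^2(U)$ there is $v\in H^1(U;\R^N)$ such that}
$$|\{v\neq f\}|\leq C_U\HH^n(J_f)^{N/n}\quad\text{and}\quad\int_U|e(v)|^2\leq C_U\int_U|e(f)|^2.$$
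\emph{The constant $C_U$ is invariant under translations and dilations.}
\medskip

We only apply it to the product of an $H^1$ map with the characteristic function of a set of finite perimeter. We also use that the supremum of an affine map on a ball is controlled by its $L^2$ average on any subset of comparable measure. Together with the usual Korn inequality, this shows that $\|v\|_{H^1(U)}\leq C\|e(v)\|_{L^2(U)}$ when $v$ vanishes on a fixed proportion of $U$.

It will be convenient to use the coordinate $t=z-\ell(x)$. If $\Phi(x,t)=(x,t+\ell(x))$, we transform a displacement $f$ into $D\Phi^T(f\circ\Phi)$, whose strain is $D\Phi^T(e(f)\circ\Phi)D\Phi$. This preserves volumes and vertical lines, and changes $|f|$ and $|e(f)|$ by bounded factors.

\begin{lem}[Extension]\label{ext}
Assume $H(L,\delta)$ in $B_1$ with $\delta$ small, and set $P:=\{x\in B_1,\ z<\ell(x)-2\delta\}$. There is $v\in H^1(P)$, vanishing for $z<0$, such that
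$$\int_P|e(v)|^2\leq C\W\quad\text{and}\quad\big|P\cap\Omega_h\cap\{w+v\neq u\}\big|\leq C\delta^{1/n}.$$
\end{lem}

{\bf Proof :} Set $f=u-w$, which vanishes for $z<0$. For $k\geq0$ consider the cylinders
$$U_k:=\{x\in B_1,\ -k-2<t+2\delta<-k\}.$$
By flatness and the coarea formula, there is a level $t_0\in(-2\delta,-\delta)$ with $\Per(\{g\leq t_0\};B_1)\leq\delta$. For $k\geq1$, pick a level in $(-2\delta-k,-2\delta-k+1)$ at which this perimeter is at most its mean value on the interval. Let $t_k$ be this level or $t_0$, whichever gives the smaller perimeter. The numbers $\pi_k:=\Per(\{g\leq t_k\};B_1)$ then satisfy
$$\pi_k\leq\delta\quad\text{and}\quad\sum_k\pi_k\leq\delta+\int_{B_1}|\nabla g|\leq C.$$
Since $|\{g\leq-\delta\}|\leq\delta$, the relative isoperimetric inequality gives $|\{g\leq t_k\}|\leq C\pi_k^{n/(n-1)}$.

The points of $U_k$ where $g(x)>t_k$ belong to $\Omega_h$, and $f\1_{\{g>t_k\}}$ has a jump set of measure at most $2\pi_k$ in $U_k$. By (K) there is $v_k\in H^1(U_k)$, equal to $f$ outside a set of measure at most $C\pi_k^{N/n}$, with $\int_{U_k}|e(v_k)|^2\leq C\int_{U_k\cap\Omega_h}|e(f)|^2$. We take $v_k=0$ if $U_k\subset\{z<0\}$.

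The difference $v_k-v_{k+1}$ vanishes on half of $U_k\cap U_{k+1}$, so its $L^2$ norm there is controlled by its strain. Gluing the $v_k$ with a partition of unity in $t$, we obtain $\tilde v\in H^1(P)$ with $\int_P|e(\tilde v)|^2\leq C\W$. It is equal to $f$ outside a set of measure at most $C\sum\pi_k^{N/n}\leq C\delta^{1/n}$.

In $\{z<0\}$, the map $\tilde v$ vanishes for $z<-2-2L$ and outside a set of measure $C\delta^{1/n}$. By Korn's inequality its $H^1$ norm there is at most $C\sqrt\W$. So $v(x,z):=\tilde v(x,z)-\tilde v(x,-|z|)$ has the required properties.\qed

\medskip
To glue $w+v$ to $u$ we need to estimate their difference in $L^2$. This is not possible on all of $\Omega_h$, because a thin pillar can bend at almost no cost. The next lemma removes such pillars. It needs no flatness.

\begin{lem}[Excavation]\label{dig}
There are $c_0,C>0$, depending only on $n$, such that the following holds. Let $g$ be Lipschitz on $B_1$, let $T\subset B_{3/4}$ be compact, let $0<\tau<\frac18$, and let $T_\tau$ be the open $\tau$-neighborhood of $T$. Set $\Omega:=\{x\in T_\tau,\ t<g(x)\}$, and let $f\in H^1(\Omega;\R^N)$ satisfy $|\{f\neq0\}|\leq c_0\tau^N$. Then there is a Lipschitz function $g_*\leq g$, equal to $g$ outside $T_\tau$, such that
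\begin{gather}
\int_{T_\tau}V(\nabla g_*)+\frac1\tau\int_{T_\tau}(g-g_*)\leq C\int_{T_\tau}V(\nabla g),\label{dig1}\\
\int_{\{x\in T,\ t<g_*(x)\}}|f|^2\leq C\tau^2\int_\Omega|e(f)|^2.\label{dig2}
\end{gather}
\end{lem}

{\bf Proof :} If $e(f)=0$ then $f=0$ and we take $g_*=g$. So we assume $e(f)\neq0$. We will choose a small $\eta$, then a large integer $K$, and then $c_0$, all depending only on $n$. A \emph{scale} is a number $s=2^{-k}s_0$ with $k\geq0$ and $s_0=\tau/(20K+30)$.

Let $y=(x,t)\in\Omega$ with $x\in T$. We say that a scale $s$ is \emph{good} for $y$ if there is a level $t'\geq t-Ks$ such that
\begin{equation}\label{good}
\Per(\{g\leq t'\};B(x,s))\leq\eta s^{n-1}\quad\text{and}\quad|\{g\leq t'\}\cap B(x,s)|\leq\tfrac12|B(x,s)|.
\end{equation}
The point $y$ is good if all scales are good for it, and bad otherwise. Observe that a point of $\Omega$ lying vertically above a bad point is bad.

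\emph{Step 1. Estimate at good points.} Let $y$ be good. For each scale $s$ and each integer $i\in[K,2K]$, set
$$U_{s,i}:=B(x,s)\times(t-(i+2)s,\,t-is).$$
We order these cylinders by decreasing $s$, and for equal $s$ by decreasing $i$. Since $U_{s/2,2K}\subset U_{s,K}$, each of them shares at least a proportion $2^{-N}$ of its volume with the next one.

Fix $U=U_{s,i}$ and take $t'$ as in \eqref{good}. Then $U\cap\{g>t'\}\subset\Omega$, the rest of $U$ has measure at most $C\eta s^N$, and the jump set of $f\1_{\{g>t'\}}$ in $U$ has measure at most $2\eta s^n$. The shape of $U$ does not depend on $K$. So if $\eta$ is small, (K) and the usual Korn inequality give an infinitesimal rigid motion $a_U$ and a set $U'\subset U\cap\Omega$ such that $|U\setminus U'|\leq2^{-N-3}|U|$ and
$$s^{-N}\int_{U'}|f-a_U|^2\leq Cs^2m_s(y)^2,\qquad m_s(y)^2:=s^{-N}\int_{\Omega\cap B(y,(2K+3)s)}|e(f)|^2.$$
For two consecutive cylinders $U_1=U_{s,i}$ and $U_2$, the set $U_1'\cap U_2'$ has measure comparable to $s^N$. Hence $|a_{U_1}(y)-a_{U_2}(y)|\leq Cs\,m_s(y)$.

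For the first cylinder, $f$ vanishes on half of $U'$ if $c_0$ is small, so $|a_U(y)|\leq Cs_0m_{s_0}(y)$. If $y$ is a Lebesgue point of $f$ and $e(f)$ in the $L^2$ sense, then $a_U(y)\to f(y)$ along the chain. Thus $|f(y)|\leq C\sum_ss\,m_s(y)$ at almost every good point. By Minkowski's inequality and Fubini's theorem,
\begin{equation}\label{chain}
\int_{X}|f|^2\leq C\tau^2\int_\Omega|e(f)|^2\quad\text{for every measurable set $X$ of good points.}
\end{equation}

\emph{Step 2. Covering the bad points.} Let $y=(x,t)$ be bad. Since $t<g(x)$, all small scales are good for $y$. Let $s$ be the smallest scale that is not. Because $s/2$ is good, we have $g>t-Ks/2$ on half of $B(x,s/2)$.

Let $t'\in(t-Ks,t-Ks/2)$. One of the two conditions in \eqref{good} fails. If it is the second one, then $\{g\leq t'\}$ and its complement both fill a fixed proportion of $B(x,s)$. For $\eta$ small, the first condition then fails too, by the relative isoperimetric inequality. So the perimeter exceeds $\eta s^{n-1}$ at all these levels. By the coarea formula and $V(\xi)\geq|\xi|-1$,
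$$\int_{B(x,s)\cap\{t-Ks<g<t\}}V(\nabla g)\geq\Big(\frac{\eta K}2-|B_1|\Big)s^n\geq s^n,$$
if $K$ is large enough.

In other words, the measure $V(\nabla g)dx$, lifted to the graph of $g$, gives mass at least $s^n$ to $B(y,(K+1)s)$. By Vitali's lemma we can select disjoint balls $D_i$ among these, of radii $\rho_i$, such that the $5D_i$ cover the bad points. We have $10D_i\subset T_\tau\times\R$ and
\begin{equation}\label{vitali}
\sum_i\rho_i^n\leq C\int_{T_\tau}V(\nabla g).
\end{equation}

\emph{Step 3. Digging.} Let $\chi_i\in C_c^\infty(10D_i;[0,1])$ be equal to $1$ on $5D_i$, with $|\nabla\chi_i|\leq1/\rho_i$. Set $\chi^k:=1-\prod_{i\leq k}(1-\chi_i)$ and
$$g_k(x):=g(x)-\int_{-\infty}^{g(x)}\chi^k(x,t)\,dt.$$
This amounts to removing the balls and letting the material above them fall down. The function $g_k$ is Lipschitz, and
$$\nabla g_k=\big(1-\chi^k(x,g(x))\big)\nabla g-\int_{-\infty}^{g(x)}\nabla_x\chi^k\,dt.$$
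Hence $V(\nabla g_k)\leq V(\nabla g)+\int_\R|\nabla\chi^k|dt$. Since $\int|\nabla\chi^k|\leq C\sum\rho_i^n$ and $\int\chi^k\leq C\tau\sum\rho_i^n$, \eqref{vitali} shows that every $g_k$ satisfies \eqref{dig1}.

The $g_k$ decrease to a function $g_\infty$. If $(x,t)$ is bad, so is every point of $\{x\}\times[t,g(x))$. Thus $\chi^k\to1$ on this segment and $g_\infty(x)\leq t$. So $\{x\in T,\ t<g_\infty(x)\}$ contains only good points, and \eqref{chain} applies to it. By dominated convergence, \eqref{dig2} holds for $g_*=g_k$ with $k$ large, with twice the constant of \eqref{chain}.\qed

\section{Decay of energy and regularity of the profile}\label{s4}

\subsection{The comparison lemma}

\begin{lem}[Comparison]\label{comp}
Let $L\geq1$ and $\varepsilon>0$, and let $\delta$ be small enough depending on $n,Q,L,\varepsilon$. Assume $H(L,\delta)$ in $B_1$. Then there is a map $w'$ on $B_{1/2}\times\R$, of class $H^1$ on bounded sets and equal to $u_0$ for $z<0$, such that $\dive\C e(w')=0$ in $\{0<z<\ell-2\delta\}$ and
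\begin{gather}
\|e(w')\|^2_{L^\infty(B_{1/4}\times(0,\infty))}\leq C\W,\label{comp1}\\
\int_{\Omega_h\cap(B_{1/2}\times\R)}Q(e(u-w'))+d(g,\delta)\leq\varepsilon(\A+\W)+\Lambda+\kappa.\label{comp2}
\end{gather}
Here $d$ is computed with $p=\nabla\ell$, and $C$ does not depend on $\varepsilon$.
\end{lem}

Note that $d(g,\delta)\geq0$, because $g'=g$ is allowed.

\medskip
{\bf Proof :} Set $E=\A+\W$. Let $k$ be a large integer, $\tau=1/(40k)$, and $\rho_i=\frac12+10i\tau$ for $0\leq i\leq k$. We will take $\delta$ small depending on $\tau$, and $C_\tau$ denotes constants that may depend on $\tau$. Let $P$ and $v$ be as in Lemma \ref{ext}. All sets are considered inside $B_1\times\R$. By flatness, $|\Omega_h\triangle P|\leq C\delta$.

\emph{Step 1. The new reference field.} Let $X_i$ be the space of maps $\psi\in H^1(P)$ that vanish for $z<0$ and for $|x|>\rho_i$. Korn's inequality, summed over slabs of unit height, gives
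\begin{equation}\label{korn}
\|\psi\|_{H^1(P)}\leq C\|e(\psi)\|_{L^2(P)}\quad\text{for }\psi\in X_k.
\end{equation}
Let $\psi_i$ minimize $\int_{P\cap\{z>0\}}Q(e(w+v+\psi))$ over $\psi\in X_i$.

Take a cutoff function $\beta(t)$ equal to $1$ for $t\geq-2$ and to $0$ for $t\leq-3$. Since $w$ solves the elasticity system for $z>0$ and $t<-1$, we have for $\psi\in X_k$
$$\Big|\int_P\C e(w):e(\psi)\Big|=\Big|\int_P\C e(w):e(\beta\psi)\Big|\leq C\sqrt\W\,\|e(\psi)\|_{L^2(P)}.$$
Hence $\int_P|e(\psi_i)|^2\leq C\W$, whatever the height of $P$.

The $-e(\psi_i)$ are the orthogonal projections of $e(w+v)$, for the scalar product defined by $Q$, on increasing subspaces. So their increments are mutually orthogonal. We can therefore choose $i<k$ such that, with $\rho=\rho_i$, $R=\{\rho<|x|<\rho+10\tau\}$ and $\phi=\psi_i-\psi_{i+1}$,
\begin{equation}\label{shell}
\int_P|e(\phi)|^2+\int_{P\cap(R\times\R)}|e(v)|^2+\int_{\Omega_h\cap(R\times\R)}|e(u-w)|^2+\int_RV(\nabla g)\leq C\tau E.
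\end{equation}

Set $w':=w+v+\psi_{i+1}$ in $P$. Over $B_{\rho+10\tau}$, this map solves the elasticity system for $z>0$, with zero traction on the top of $P$. Its energy in $\{z>0\}$ is at most $C\W$ in each ball of radius $1$. We use the standard gradient estimates for systems with constant coefficients, in the interior and at a flat boundary. Near $\{z=0\}$ we apply them to $w'-w$, and elsewhere to $w'$ minus a rigid motion. They give $|e(w')|^2\leq C_\tau\W$ over $B_{\rho+9\tau}$, and $|e(w')|^2\leq C\W$ over $B_{1/4}$.

Near the top of $P$ the same bounds hold for $|\nabla(w'-a)|^2$, for a single rigid motion $a$. We extend $w'$ above $P$ by making $w'-a$ independent of $z$. This preserves the bounds, and in particular \eqref{comp1} holds. We extend $\phi$ above $P$ by even reflection in $t$, so that $\int|\nabla\phi|^2\leq C\tau E$ by \eqref{korn}.

\emph{Step 2. The competitor.} Consider $f:=u-w'-\phi$ in the part of $\Omega_h$ where $\rho<|x|<\rho+9\tau$. In $P$ it equals $u-w-v$, because $\psi_i$ vanishes there. The part outside $P$ has measure at most $C\delta$. So $|\{f\neq0\}|\leq C\delta^{1/n}$, and by \eqref{shell}
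$$\int|e(f)|^2\leq C\tau E+C_\tau\delta\W\leq C\tau E.$$
We apply Lemma \ref{dig}, in the coordinates $(x,t)$, with $T=\{\rho+3\tau\leq|x|\leq\rho+4\tau\}$. It gives a function $g_*$.

Let $g'$ be any function allowed in the definition of $d(g,\delta)$. Define $\hat h$ as $\ell+g'$ in $B_{1/2}$, as $\ell+g_*$ in $T_\tau$ and as $h$ elsewhere, and then truncate it to $[0,M]$. Let $\zeta(x)$ be a cutoff function that goes from $1$ to $0$ across $T$, with $|\nabla\zeta|\leq2/\tau$, and set
$$\hat u:=\zeta(w'+\phi)+(1-\zeta)u.$$
Where $\zeta<1$ we have $\hat h\leq h$, so $(\hat u,\hat h)$ is admissible.

The integrals of $DF(p)\cdot\nabla g_*$ and $DF(p)\cdot\nabla g$ are equal. Hence \eqref{taylor}, \eqref{dig1} and \eqref{shell} give
\begin{equation}\label{surf}
\int_{B_1}F(\nabla\hat h)\leq\int_{B_1}F(p+\nabla g')+C\tau E.
\end{equation}
The excavated volume is at most $C\tau\A\leq C\tau$, so $\int|\hat h-h|\leq1$ when $\tau$ is small.

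The two pairs agree outside $\Gamma:=B_{\rho+6\tau}\times(0,\infty)$. On $\Gamma$ we define
$$Y:=e(u-w')\1_{\Omega_h}\quad\text{and}\quad\hat Y:=e(\hat u-w')\1_{\Omega_{\hat h}}.$$
Step 1 gives $\int_\Gamma|Y|^2\leq CE$. Since $\hat u-w'=\phi+(1-\zeta)f$, estimate \eqref{dig2} gives $\int_\Gamma|\hat Y|^2\leq C\tau E$.

\emph{Step 3. The elastic energy.} Let $\Sigma$ be the intersection of $\Gamma$ with
$$(\Omega_h\triangle P)\cup(\Omega_{\hat h}\triangle P)\cup(P\cap\Omega_h\cap\{u\neq w+v\}).$$
It consists of a set of measure at most $C\delta^{1/n}$ and of the excavated part of $P$. The latter has measure at most $C\tau$ and lies over $R$, where $w'=w+v-\phi$. Using \eqref{shell} there, we get
\begin{equation}\label{sigma}
\int_\Sigma|e(w')|^2\leq C_\tau\delta^{1/n}\W+C\tau E\leq C\tau E.
\end{equation}
The elastic energy of $(u,h)$ minus that of $(\hat u,\hat h)$ is equal to
\begin{equation}\label{expand}
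\int_\Gamma Q(Y)-\int_\Gamma Q(\hat Y)+\int_\Gamma Q(e(w'))(\1_{\Omega_h}-\1_{\Omega_{\hat h}})+2\int_\Gamma\C e(w'):(Y-\hat Y).
\end{equation}
The second and third terms are bounded by $C\tau E$.

For the last term, observe that $u-\hat u=-\psi_i$ on $(\Gamma\cap P)\setminus\Sigma$. Therefore $Y-\hat Y+e(\psi_i)\1_P$ vanishes almost everywhere in $\Gamma\setminus\Sigma$. On the other hand $\int_P\C e(w'):e(\psi_i)=0$, because $\psi_i\in X_{i+1}$. So the last term equals
$$2\int_\Sigma\C e(w'):\big(Y-\hat Y+e(\psi_i)\1_P\big),$$
and by \eqref{sigma} it is bounded by $C\sqrt\tau E$.

We insert \eqref{surf} and \eqref{expand} in \eqref{almost}, and take the supremum over $g'$. Since $w'$ does not depend on $g'$, this gives \eqref{comp2} with $C\sqrt\tau$ in place of $\varepsilon$. It remains to choose $\tau$ small.\qed

\begin{lem}[Decay]\label{decay}
For every $L\geq1$ there are $\theta\in(0,\frac14]$ and $\varepsilon_2,E_*>0$ with the following property. Assume i), ii) and iv) of Hypothesis $H$ in $B_1$, and let $0<E\leq E_*$ satisfy
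$$\A+\W\leq E\quad\text{and}\quad\Lambda+\kappa\leq\varepsilon_2E.$$
Then there are an affine function $\ell'$ with $|(\ell'-\ell)(0)|+|\nabla(\ell'-\ell)|\leq C\sqrt E$, and a reference field for $(B_\theta,\ell')$, whose excesses in $B_\theta$ satisfy $\A'+\W'\leq\theta^{1/2}E$.
\end{lem}

{\bf Proof :} Given $\theta$, take $\varepsilon_1$ from Lemma \ref{area} and set $\varepsilon_2=\min(\varepsilon_1/2,\theta^{n+1})$. Take $\delta\leq\theta/4$ from Lemma \ref{comp}, with $\varepsilon=\varepsilon_2$. If $E_*$ is small, then $H(L,\delta)$ holds and $E^{1/4}\leq\delta$. The right-hand side of \eqref{comp2} is at most $2\varepsilon_2E$, so Lemma \ref{area} gives $\ell'=\ell+l$ with $\A'\leq C\theta^2E$.

For $E_*$ small we have $\ell'-\theta\leq\ell-2\delta$ on $B_\theta$. Thus $w'$ is a reference field for $(B_\theta,\ell')$, and
$$\W'\leq C\theta\W+C\theta^{-n}\varepsilon_2E\leq C\theta E.$$
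We choose $\theta$ so that $C(\theta+\theta^2)\leq\theta^{1/2}$.\qed

\subsection{Proof of the main theorem}

{\bf Proof of Theorem \ref{main}:} Let $x_0$ be as in the statement, and let $L$ be given by Lemma \ref{blow}. Let $\varepsilon>0$ be small, and let $\delta\leq\varepsilon^2$ be small enough for Lemma \ref{comp}. We work with the pairs $(u_j,h_j)$ of Lemma \ref{approx} and the functions $\ell_r$ of Lemma \ref{blow}. Since $h(x_0)>0$, we have $\ell_r\geq10r$ on $B(x_0,r)$ for small $r$. So for each small $r$ and all large $j$, Hypothesis $H(L,\delta)$ holds in $B(x_0,r)$ with any reference field.

\emph{Step 1. The elastic excess becomes small.} Fix $\vartheta\leq\frac14$ such that $C\vartheta\leq\frac14$, where $C$ is the constant in \eqref{comp1}. Set $r_k=\vartheta^kr_0$ with $r_0$ small. Both $\ell_{r_k}$ and $\ell_{r_{k+1}}$ are close to $h$ in $L^1$, so they differ by at most $C\delta^2r_k$ on $B(x_0,r_{k+1})$. For small $\delta$, the map $w'$ obtained from Lemma \ref{comp} at the radius $r_k$ is therefore a reference field at the radius $r_{k+1}$.

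We start with $w=u_0$, whose elastic excess $\W_0$ at the radius $r_0$ is bounded uniformly in $j$. For each $k$ and all large $j$, we get by induction
$$\W_{k+1}\leq\tfrac14\W_k+C\big(\varepsilon(L+\W_k)+\Lambda r_k+\kappa_jr_k^{-n}\big).$$
If $C\varepsilon\leq\frac14$, it follows that $\limsup_{k}\limsup_{j}\W_k\leq C\varepsilon$. We fix $k$ so large that, with $r=r_k$, we have $\W_k\leq C\varepsilon$ and $\Lambda r+\kappa_jr^{-n}\leq\varepsilon^2$ for all large $j$.

\emph{Step 2. The area excess becomes small.} We rescale $B(x_0,r)$ to $B_1$ and apply Lemma \ref{comp} once more. The right-hand sides of \eqref{comp1} and \eqref{comp2} are now at most $C\varepsilon$. Lemma \ref{cacc} with $\gamma=0$ and $\tau=\varepsilon$ gives
$$\int_{B_{1/4}}V(\nabla g)+V(g)\leq C(\varepsilon L+\varepsilon^{-2}\delta^2+\varepsilon)\leq C\varepsilon.$$
We return to the original variables. Let $x\in B:=B(x_0,r/8)$. For all large $j$, the map $w'$ is a reference field for $(B(x,r/8),\ell_r)$, and in this ball $\A+\W\leq E_0:=C\varepsilon$.

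\emph{Step 3. Iteration.} Take $\theta$, $\varepsilon_2$ and $E_*$ from Lemma \ref{decay}, with $L+1$ in place of $L$. Set $s_i=\theta^ir/8$ and $E_i=\theta^{i/2}E_0$. We apply that lemma successively in the balls $B(x,s_i)$, with $E=E_i$.

This is possible if $\varepsilon$ was chosen small enough. Indeed, $E_i\leq E_*$, and the slopes change in total by at most $C\sum\sqrt{E_i}\leq1$. The lower bound on $\ell$ in ii) is preserved at each step. Finally $\Lambda s_i\leq\varepsilon_2E_i/2$, and for each fixed $i$ we have $\kappa_js_i^{-n}\leq\varepsilon_2E_i/2$ when $j$ is large.

So for each $i$ and all large $j$ there is a vector $p_{i,j}$, of length at most $L+1$, such that
$$\int_{B(x,s_i)}|\nabla h_j-p_{i,j}|\leq Cs_i^n\sqrt{E_i}.$$
We let $j\to\infty$ along a subsequence and use Lemma \ref{approx}. For all $x\in B$ and $s\leq r/8$ we obtain a vector $p$, of length at most $L+1$, such that
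$$|Dh-p\,dx|(B(x,s))\leq Cs^n(s/r)^{1/4}\quad\text{and}\quad S(B(x,s))\leq F(p)|B_s|+Cs^n(s/r)^{1/4}.$$
By the first estimate and Campanato's criterion, $h\in C^{1,1/4}_{loc}(B)$. By the second one, $S$ is absolutely continuous in $B$ with density at most $F(\nabla h)$. So the cracks have zero measure in $B\times\R$. We shrink $B$ so that $0<h<M$ on $\overline B$. By (K), $u$ belongs to $H^1(\{x\in B,\ -1<z<h(x)\})$.

\emph{Step 4. Analyticity.} The rest of the argument is classical, compare \cite{KLM}. Over $B$, the map $u$ solves the elasticity system, with zero traction on the graph of $h$ and with $u=u_0$ on $\{z=0\}$. By Schauder's theory it is $C^{1,1/4}$ up to the graph. We extend it across the graph in a $C^1$ way, and compare $h$ with $h+t\varphi$, where $\varphi\in C_c^\infty(B)$ has zero mean. This gives
\begin{equation}\label{EL}
\dive\big(DF(\nabla h)\big)=Q(e(u))(x,h(x))+\text{constant}\quad\text{in }B.
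\end{equation}
Hence $h\in C^{2,1/4}_{loc}(B)$. By induction $h$ is smooth and $u$ is smooth up to the graph.

Near a point of $B\times\{0\}$, let $\Theta(x,t)$ be harmonic for $t<0$ and smooth up to $t=0$, with $\Theta(x,0)=h(x)$. Adding a multiple of $t$, we may assume that $\partial_t\Theta>0$. Set $\tilde u(x,t)=u(x,\Theta(x,t))$. Then $(\Theta,\tilde u)$ solves an analytic second order system in a half ball. Its boundary conditions are \eqref{EL} and the traction condition.

Since \eqref{EL} is of second order in $\Theta$ and only of first order in $\tilde u$, the principal part of the linearized problem is triangular. Its first block is the Laplacian, with an elliptic tangential operator as boundary condition. Its second block is the traction problem for $Q$, after a linear change of variables. Both are elliptic and satisfy the complementing condition. By Morrey's theorem \cite[Section 6.8]{Mo}, smooth solutions of such analytic problems are analytic up to the boundary.

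So $h$ is analytic in $B$, and $u$ is analytic up to the graph. The same theorem for linear systems applies in the interior and on $\{z=0\}$. Thus $x_0$ is regular.\qed

\end{document}
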